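\documentclass[11pt, reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[hmarginratio=1:1]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\Rem}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[The disk is not optimal to second order]{The disk is not optimal to second order\\ for high eigenvalues of the Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

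\begin{abstract}
We prove that the $n$-th Dirichlet eigenvalue of a planar set of unit area can be smaller than that of the disk by a fixed multiple of $\sqrt n$, which is the order of the second term in Weyl's asymptotics. Likewise, the $n$-th Neumann eigenvalue can be larger by a multiple of $\sqrt n$. Moreover, we show that the boundaries of optimal sets for the Dirichlet problem do not converge to a circle in $C^1$, or even in $W^{1,1}$.
\end{abstract}

\maketitle

\section{Introduction and main result}

In this paper we ask how small the $n$-th Dirichlet eigenvalue, and how large the $n$-th Neumann eigenvalue, of a planar set of given area can be when $n$ is large. Two-term spectral asymptotics suggest that the disk gives the answer, up to negligible errors. We show that it does not.

For $\sharp\in\{\mathrm D,\mathrm N\}$ let $\lambda_1^\sharp(\Omega)\leq\lambda_2^\sharp(\Omega)\leq\dots$ be the eigenvalues of the Dirichlet or Neumann Laplacian $-\Delta_\Omega$ in $\Omega\subset\R^2$, and let $N^\sharp_\Omega(\lambda)=\#\{n:\lambda_n^\sharp(\Omega)<\lambda\}$. In all formulas the upper sign refers to the Dirichlet case. If $\Omega$ is smooth and its periodic billiard trajectories have measure zero, then by a theorem of Ivrii~\cite{Ivrii}
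\begin{equation}\label{eq:weyl}
N_\Omega^\sharp(\lambda)=\frac{|\Omega|}{4\pi}\lambda\mp\frac{\Haus^1(\partial\Omega)}{4\pi}\sqrt\lambda+o(\sqrt\lambda)\qquad\text{as }\lambda\to\infty\,.
\end{equation}
For the disk $B$ of unit area this reads
\begin{equation}\label{eq:disk}
N_B^\sharp(\lambda)=\frac{\lambda}{4\pi}\mp\sqrt{\frac\lambda{4\pi}}+o(\sqrt\lambda)\,,
\qquad
\lambda_n^\sharp(B)=4\pi n\pm4\pi\sqrt n+o(\sqrt n)\,.
\end{equation}

Consider the shape optimization problems
\begin{align*}
M^{\mathrm D}(\lambda)&=\max\{N^{\mathrm D}_\Omega(\lambda):\Omega\subset\R^2\text{ open},\ |\Omega|=1\}\,,\\
M^{\mathrm N}(\lambda)&=\min\{N^{\mathrm N}_\Omega(\lambda):\Omega\subset\R^2\text{ bounded, open and Lipschitz},\ |\Omega|=1\}\,.
\end{align*}
All competitors share the first term in~\eqref{eq:weyl}, and the isoperimetric inequality says that the disk has the best second term. One is therefore led to expect that
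\begin{equation}\label{eq:expected}
M^\sharp(\lambda)=N_B^\sharp(\lambda)+o(\sqrt\lambda)
\end{equation}
and that optimizers converge to a disk. Frank and Larson~\cite{FL20} state the convergence as an open question, together with this heuristic, for the Riesz means $\Tr(-\Delta_\Omega-\lambda)_-^\gamma$ of every order $\gamma\geq0$. The problems above are the case $\gamma=0$. This case amounts to optimizing individual eigenvalues, and it is the one from which the subject started~\cite{AF12,AF13,BucurFreitas,ColboisElSoufi}.

Our main result is that \eqref{eq:expected} is false.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that, for all sufficiently large $\lambda$,
\[
M^{\mathrm D}(\lambda)\geq\frac\lambda{4\pi}-(1-c)\sqrt{\frac\lambda{4\pi}}
\qquad\text{and}\qquad
M^{\mathrm N}(\lambda)\leq\frac\lambda{4\pi}+(1-c)\sqrt{\frac\lambda{4\pi}}\,.
\]
\end{theorem}

In terms of eigenvalues, and with a smaller $c>0$, this says that for all large $n$
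\begin{equation}\label{eq:eigenvalues}
\inf_{|\Omega|=1}\lambda_n^{\mathrm D}(\Omega)\leq\lambda_n^{\mathrm D}(B)-c\sqrt n\,,
\qquad
\sup_{|\Omega|=1}\lambda_n^{\mathrm N}(\Omega)\geq\lambda_n^{\mathrm N}(B)+c\sqrt n\,.
\end{equation}

One might suspect that thin or perforated sets are responsible. In fact the disk is beaten by smooth domains in each of its $C^1$ neighborhoods.

\begin{theorem}\label{thm:local}
For every $\eps>0$ there is a $c>0$ with the following property. Let $\sharp\in\{\mathrm D,\mathrm N\}$ and $q>1$. For all sufficiently large $\Lambda$ there are a $\lambda\in[\Lambda,q\Lambda]$ and a domain $\Omega$ of unit area, given in polar coordinates by $r<\varrho(\theta)$ with $\varrho$ smooth and $\|\varrho-\pi^{-1/2}\|_{C^1}\leq\eps$, such that
\[
\pm\bigl(N_\Omega^\sharp(\lambda)-N_B^\sharp(\lambda)\bigr)\geq c\sqrt\lambda\,.
\]
\end{theorem}

In the Dirichlet case we also show that a Jordan domain can achieve such a gain only by having a definite excess of perimeter.

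\begin{theorem}\label{thm:perimeter}
Let $\Omega_j$ be rectifiable Jordan domains of unit area with $\Haus^1(\partial\Omega_j)\to\Haus^1(\partial B)$, and let $\lambda_j\to\infty$. Then
\[
N^{\mathrm D}_{\Omega_j}(\lambda_j)\leq N^{\mathrm D}_B(\lambda_j)+o\bigl(\sqrt{\lambda_j}\bigr)\,.
\]
\end{theorem}

Together these results answer the convergence question for $\gamma=0$ in the negative, if convergence is understood in a sense that controls the length of the boundary curve.

\begin{corollary}\label{cor:shape}
There is an $\eps>0$ such that, for all large $\lambda$, no optimizer for $M^{\mathrm D}(\lambda)$ is a Jordan domain with $\Haus^1(\partial\Omega)\leq\Haus^1(\partial B)+\eps$. The same holds, for all large $n$, for minimizers of $\lambda_n^{\mathrm D}$ among sets of unit area. In particular, there is no sequence of such optimal sets with $\lambda\to\infty$ or $n\to\infty$ whose boundaries converge to a circle as curves in $C^1$ or in $W^{1,1}$.
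\end{corollary}

\begin{proof}
Otherwise Theorem~\ref{thm:perimeter} applies to a sequence of optimizers, which contradicts Theorem~\ref{thm:main} and~\eqref{eq:disk}. For a sequence of minimizers $\Omega_n$ we apply Theorem~\ref{thm:perimeter} at the energies $\lambda_n^{\mathrm D}(\Omega_n)+1$. This gives $\lambda_n^{\mathrm D}(\Omega_n)\geq\lambda_n^{\mathrm D}(B)-o(\sqrt n)$, which contradicts~\eqref{eq:eigenvalues}.
\end{proof}

Let us compare Theorem~\ref{thm:main} with earlier work, most of which points in the opposite direction. Among rectangles, and more generally cuboids, the isoperimetric heuristic is correct even for $\gamma=0$ \cite{AF13,vdBergBucurGittins,GittinsLarson}. Among convex sets it was confirmed for $\gamma\geq1$ in~\cite{FL20}. For convex planar sets it is now known for every $\gamma>0$ and both boundary conditions, including the analogue of~\eqref{eq:expected}; see \cite{FL25,FL26} and the survey~\cite{FLsurvey}. If the perimeter is prescribed instead of the area, minimizers of $\lambda_n^{\mathrm D}$ converge to a disk~\cite{BucurFreitas}. The first term in~\eqref{eq:expected} is tied to P\'olya's conjecture~\cite{ColboisElSoufi}, which Tang and Wang \cite{TW1,TW2} recently proved for simply connected planar domains (Lipschitz ones in the Neumann case). Our results are consistent with that conjecture.

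On the negative side, Berger~\cite{Berger} showed that the disk does not minimize $\lambda_n^{\mathrm D}$ for $n\notin\{1,3\}$, and there are smooth domains for which the remainder in~\eqref{eq:weyl} is at least of order $\lambda^{1/4}$ on average~\cite{EPT}. Both facts are compatible with~\eqref{eq:expected}. A failure of the heuristic of a different kind was found in~\cite{BaurLarson} for Robin problems on cuboids.

We now describe the proof of Theorem~\ref{thm:local}. Fix a small number $\ell$ and let $k$ be a large frequency. On two opposite arcs of the unit circle, of length about $\ell$, we cut the boundary into facets of length about $1/(\ell\sqrt k)$. Each facet is an arc of a circle centered at the opposite pole. The facets are tilted by about $\ell$, so the perimeter grows by $O(\ell^3)$ and the second term in~\eqref{eq:weyl} deteriorates by $O(\ell^3k)$. We show that in return the counting function oscillates with an amplitude at least of order $\ell^2k$. There are three ingredients.

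\begin{enumerate}
\item[(i)] Any two facets on opposite sides, with radii $\rho$ and $\rho'$, lie on a periodic orbit of length exactly $2\rho\rho'$. If the radii are taken from two arithmetic progressions, all these $\ell^4k$ orbits resonate at the same frequency. They are only weakly hyperbolic, and together they produce at least of order $\delta\log(1/\delta)\,\ell^2k$ eigenfrequencies in an interval of length $2\delta$.

\item[(ii)] We stretch the rest of the domain by a random amount of order $1/k$. On average, all of phase space except a part of measure $O(\ell^2)$ then contributes exactly its Weyl density. So the rest of the spectrum can cancel only $O(\delta\ell^2k)$ of these eigenfrequencies, and the logarithm wins.

\item[(iii)] It remains to see that the oscillation takes place around the two-term expression in~\eqref{eq:weyl}. Averaged asymptotics in the spirit of~\cite{FL20,FL25} need a long range of frequencies, whereas our domain is tuned to a single one. However, each of the two arcs can be tuned to any frequency in a long range by changing only the other arc, and finite speed of propagation separates their contributions.
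\end{enumerate}

Several of the tools are classical. The arrangement of the facets is the focusing geometry of Johansson's X-ray spectrometer~\cite{Johansson}. That coinciding orbit lengths force a large remainder is familiar from periodic flows~\cite{SafarovVassiliev} and from Selberg's argument for arithmetic surfaces~\cite{Hejhal}. Our quasimodes are Gaussian beams as in~\cite{Ralston}, and the logarithm is the one attached to hyperbolic equilibria, compare~\cite{CdVParisse}. Step (ii) is a form of spectral averaging~\cite{CombesH}. The proof of Theorem~\ref{thm:perimeter} starts from the boundary monodromy of Tang and Wang~\cite{TW1} and from Baur's exact formula~\cite{Baur}. These recent preprints are not used for Theorems~\ref{thm:main} and~\ref{thm:local}.

Three questions are not settled here.

(1) We do not determine the true second term of $M^\sharp(\lambda)$, and our constant $c$ is small.

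(2) We do not decide whether optimizers converge to a disk in a weak sense, such as in measure or in the Hausdorff distance.

(3) The construction uses the inscribed angle theorem, and we do not know whether the ball is optimal to second order in dimensions $d\geq3$.

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} fixes notation and collects two facts about averages of the Weyl remainder. The domains, their periodic orbits and the quasimodes are constructed in Section~\ref{sec:geometry}. Theorems~\ref{thm:main} and~\ref{thm:local} are proved in Section~\ref{sec:main}, and Theorem~\ref{thm:perimeter} in Section~\ref{sec:perimeter}. The appendix contains the proof of a uniform version of the averaged asymptotics.

\section{Notation and Preliminaries}\label{sec:prelim}

We fix a boundary condition and drop the superscript $\sharp$. The open unit disk is denoted by $\D$. We also fix an even $\zeta\in C_0^\infty((-1/4,1/4))$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $[-1/8,1/8]$.

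In Sections~\ref{sec:prelim}--\ref{sec:main} there is a small parameter $\ell$ and a large parameter $K$. The letters $C,c$ denote positive absolute constants, and the constants in $O(\ell^j)$ are absolute as well. The symbol $o(\cdot)$, and $O(\cdot)$ applied to a power of $K$ or of a frequency comparable to $K$, refer to the limit $K\to\infty$ with $\ell$ and the other parameters of the construction fixed. These are uniform in the domains and orbits under consideration.

For $\kappa>0$ we define the remainder
\[
\Rem_\Omega(\kappa)=N_\Omega(\kappa^2)-\frac{|\Omega|}{4\pi}\kappa^2\pm\frac{\Haus^1(\partial\Omega)}{4\pi}\kappa\,,
\]
and we extend it to an odd function on $\R$. Fix an even, strictly positive Schwartz function $\psi$ with $\int\psi=1$ whose Fourier transform is supported in $(-1/4,1/4)$, and put
\[
\overline\Rem_\Omega=\psi*\Rem_\Omega\,.
\]
Let $\mathcal C_K$ be the class of domains $\{r<\varrho(\theta)\}$ with $\varrho$ smooth and
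\[
|\varrho-1|\leq1/2\,,\qquad|\varrho'|\leq1\,,\qquad|\varrho''|\leq K^{3/4}\,.
\]
These domains are almost flat on the scale $1/K$, and so two-term asymptotics hold for them uniformly after averaging over a long range of frequencies.

\begin{lemma}\label{lem:average}
For large $K$ and $\Omega\in\mathcal C_K$ we have $|\Rem_\Omega(\kappa)|\leq C(K^2+\kappa^2)$ for all $\kappa$. Moreover,
\[
\int_\R w(\kappa)\,\overline\Rem_\Omega(K\kappa)\,d\kappa=o(K)\,,
\]
uniformly for $\Omega\in\mathcal C_K$ and for $w$ supported in $[1,2]$ and bounded in $C^2$.
\end{lemma}

The proof is given in Appendix~\ref{app}. The second fact is that $\overline\Rem_\Omega$ depends on $\Omega$ in a local way.

\begin{lemma}\label{lem:local}
Let $\Omega,\Omega^+,\Omega^-$ be smooth bounded domains, and assume that $\Omega^\pm$ are symmetric with respect to the $x_1$-axis. If $\Omega$ coincides with $\Omega^+$ in $\{x_2>-1/2\}$ and with $\Omega^-$ in $\{x_2<1/2\}$, then
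\[
2\,\overline\Rem_\Omega=\overline\Rem_{\Omega^+}+\overline\Rem_{\Omega^-}\,.
\]
\end{lemma}

\begin{proof}
The corresponding identity holds for the area and the perimeter. The convolution of $\psi$ with $\operatorname{sgn}(\kappa)N_\Omega(\kappa^2)$, evaluated at $k$, equals $\Tr\psi_k(\sqrt{-\Delta_\Omega})$, where $\psi_k=\psi*\one_{[-k,k]}$. Since $\psi_k$ is even with Fourier transform supported in $(-1/4,1/4)$, this operator is a superposition of the operators $\cos(t\sqrt{-\Delta_\Omega})$ with $|t|<1/4$. By finite speed of propagation, its kernel at $(x,x)$ agrees with that for $\Omega^+$ if $x_2>0$ and with that for $\Omega^-$ if $x_2<0$. We integrate in $x$ and use the symmetry.
\end{proof}

\section{Geometric constructions}\label{sec:geometry}

In this section we build the domains and the resonant states that they carry. We let $e=(0,1)$ and measure the polar angle $\theta$ from $e$. We put
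\[
P=\frac1{\ell\sqrt K}\,,
\]
and we call a number $a$ \emph{admissible} if $K^{-1/2}\leq a\leq2K^{-1/2}$. For such $a$ let
\[
\mathcal I_a=\{\alpha\in[\ell,2\ell]:2\cos\alpha\in a\mathbb Z\}\,.
\]
If $\ell$ is small and $K$ is large, then $\#\mathcal I_a\geq\ell^2\sqrt K$, and the numbers $2\alpha$, $\alpha\in\mathcal I_a$, are at mutual distance at least $P/2$.

The circle with center $-e$ and radius $2\cos\alpha$ meets $\partial\D$ at $\theta=\pm2\alpha$. For $|\theta|\leq5\ell$ it is a graph $r=\varrho_\alpha(\theta)$ with $|\varrho_\alpha'|\leq C\ell$ and $|\varrho_\alpha''|\leq C$.

\begin{definition}
For admissible $a$ and $|\theta|\leq\pi/2$ let
\[
\varrho^a(\theta)=1+\sum_{\alpha\in\mathcal I_a}\zeta\Bigl(\frac{|\theta|-2\alpha}P\Bigr)\bigl(\varrho_\alpha(\theta)-1\bigr)\,.
\]
For admissible $a$ and $b$, let $\Omega_{a,b}$ be the domain whose upper half is given by $r<\varrho^a(\theta)$ and whose lower half is the mirror image of the set given by $r<\varrho^b(\theta)$. The arcs $|\theta\mp2\alpha|\leq P/8$ of its boundary, and the corresponding arcs in the lower half, are called \emph{facets}.
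\end{definition}

The terms in the sum have disjoint supports, and $|\varrho_\alpha-1|\leq C\ell P$ on these. Hence
\begin{equation}\label{eq:rho}
|\varrho^a-1|\leq CK^{-1/2}\,,\qquad|(\varrho^a)'|\leq C\ell\,\one_{\{|\theta|\leq5\ell\}}\,,\qquad|(\varrho^a)''|\leq C\sqrt K\,.
\end{equation}

We also need to stretch these domains away from the facets. Fix $F\in C^\infty(\R)$ with $F=0$ on $[-5\ell,5\ell]$ and $F'>0$ elsewhere. For $\sigma$ in a bounded set let $\Omega_{a,b,\sigma}$ be the image of $\Omega_{a,b}$ under the map
\begin{equation}\label{eq:stretch}
x\mapsto\bigl(x_1+\sigma K^{-1}F(x_1),\,x_2\bigr)\,.
\end{equation}
By \eqref{eq:rho}, for large $K$ this domain belongs to $\mathcal C_K$, its radial function is $C\ell$-close to $1$ in $C^1$, and
\begin{equation}\label{eq:perimeter}
|\Omega_{a,b,\sigma}|=\pi+o(1)\,,\qquad\Haus^1(\partial\Omega_{a,b,\sigma})\leq2\pi+C\ell^3\,.
\end{equation}

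For $(\alpha,\beta)\in\mathcal I_a\times\mathcal I_b$ consider the points
\begin{align*}
A_0=A_4&=(\sin2\alpha,\cos2\alpha)\,,&A_1&=(\sin2\beta,-\cos2\beta)\,,\\
A_2&=(-\sin2\alpha,\cos2\alpha)\,,&A_3&=(-\sin2\beta,-\cos2\beta)\,.
\end{align*}
Each lies on $\partial\D$ and at the center of a facet. We call the segment from $A_{i-1}$ to $A_i$ the $i$-th leg and denote its length by $L_i$. Indices are taken modulo $4$.

\begin{lemma}\label{lem:orbit}
The four legs form a periodic billiard orbit in $\Omega_{a,b}$, with
\[
L_1=L_3=2\cos(\alpha+\beta)\,,\qquad L_2=L_4=2\cos(\alpha-\beta)\,.
\]
At each vertex, the radius $\rho$ of the facet and the angle of incidence $\iota$ satisfy
\begin{equation}\label{eq:power}
p:=\frac2{\rho\cos\iota}=\frac4{L_1+L_2}=\frac1{L_1}+\frac1{L_2}+O(\ell^4)\,.
\end{equation}
If $k=\pi/(ab)+\pi/8$, then the total length $L$ of the orbit satisfies
\begin{equation}\label{eq:resonance}
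e^{ikL}=-1+O(\ell^2)\,.
\end{equation}
\end{lemma}

\begin{proof}
The normal of the facet at $A_1$ points to $e$, which is the midpoint of the arc of $\partial\D$ from $A_0$ to $A_2$. By the inscribed angle theorem it makes the angle $\alpha$ with both legs at $A_1$. So the law of reflection holds there, with $\iota=\alpha$ and $\rho=2\cos\beta$. The other vertices are treated in the same way, with $\alpha$ and $\beta$ interchanged at $A_0$ and $A_2$.

The formulas for the lengths are immediate. They give $L_1+L_2=4\cos\alpha\cos\beta$ and $L_2-L_1=4\sin\alpha\sin\beta$. Since
\[
\frac1{L_1}+\frac1{L_2}-\frac4{L_1+L_2}=\frac{(L_2-L_1)^2}{L_1L_2(L_1+L_2)}\,,
\]
we obtain \eqref{eq:power}. Finally, $L=2(2\cos\alpha)(2\cos\beta)\in2ab\,\mathbb Z$. Therefore $e^{ikL}=e^{i\pi L/8}$, and $L=8+O(\ell^2)$.
\end{proof}

From now on we assume that $a$ and $b$ are admissible with $K\leq\pi/(ab)\leq2K$, and we put
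\begin{equation}\label{eq:k}
k=\frac\pi{ab}+\frac\pi8\,.
\end{equation}
Along the $i$-th leg we use Cartesian coordinates $(t,y)$ in which the leg is $[0,L_i]\times\{0\}$. We orient the $y$-axes so that the reflection at $A_i$ maps the $y$-direction of the $i$-th leg to that of the next one. This is consistent because the number of reflections is even. We write $Y=\sqrt k\,y$ and $U(t)=e^{it\partial_Y^2/2}$. For $0<\delta_1<1$ let
\[
\mathcal S=\Bigl\{(\xi,\eta):1\leq\xi,\eta\leq\frac1{100\,\ell}\,,\ \xi\eta\leq\frac{\delta_1}{\ell^2}\Bigr\}\,.
\]

\begin{lemma}[Quasimodes]\label{lem:quasimode}
Let $\ell$ be small depending on $\delta_1$, and let $K$ be large depending on $\delta_1$ and $\ell$. For every $(\alpha,\beta)\in\mathcal I_a\times\mathcal I_b$ and $(\xi,\eta)\in\mathcal S$ there is a $\Psi\in C^\infty(\overline{\Omega_{a,b}})$ which satisfies the boundary condition, is supported in $\{|x_1|<5\ell\}$, and obeys
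\begin{equation}\label{eq:quasimode}
\|\Psi\|\leq C\,,\qquad\|(\Delta+k^2)\Psi\|\leq C\delta_1k\,.
\end{equation}
Moreover, in the coordinates of the first leg,
\begin{equation}\label{eq:firstleg}
\bigl\|\Psi-k^{1/4}e^{ikt}\,(U(t)u_1)(\sqrt k\,y)\bigr\|_{L^2(\{1/2<t<3/2,\ |y|<k^{-1/3}\})}\leq C\delta_1\,,
\end{equation}
where $u_1(Y)=e^{-iY^2/(2L_1)}f_0(Y)$ and $f_0(Y)=\pi^{-1/4}e^{-(Y-\xi)^2/2+i\eta Y}$.
\end{lemma}

\begin{proof}
We proceed in three steps.

\textbf{Step 1:} We follow the transverse profile once around the orbit. From the explicit kernel of $U$ we have $U(L_i)=e^{-i\pi/4}Q_i\mathcal F_iQ_i$, where $Q_i$ is multiplication by $e^{iY^2/(2L_i)}$ and
\[
\mathcal F_if(Y)=(2\pi L_i)^{-1/2}\int_\R e^{-iYY'/L_i}f(Y')\,dY'\,.
\]
For $i=1,\dots,4$ put
\[
f_i=\mp e^{ikL_i-i\pi/4}\mathcal F_if_{i-1}\,,\qquad u_i=Q_i^{-1}f_{i-1}\,.
\]
Each $|f_i|=|U(L_i)u_i|$ is a normalized Gaussian whose width is comparable to $1$ and whose center has modulus at most $1/(50\ell)$.

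Let $\mu=L_1/L_2=1+O(\ell^2)$. Then $\mathcal F_2\mathcal F_1f(Y)=\mu^{1/2}f(-\mu Y)$, and therefore
\[
f_4(Y)=-e^{ikL}\mu f_0(\mu^2Y)\,.
\]
Since $Y\partial_Y+\frac12$ generates the unitary dilations, \eqref{eq:resonance} gives
\[
\|f_4-f_0\|\leq C\ell^2+|\log\mu^2|\,\|(Y\partial_Y+\tfrac12)f_0\|\leq C\ell^2\xi\eta\leq C\delta_1\,.
\]

Let $E$ be multiplication by $e^{-ipY^2/2}$. For $i\leq3$ we have
\[
\mp e^{ikL_i}E\,U(L_i)u_i=Q_{i+1}EQ_i\,u_{i+1}\,.
\]
For $i=4$ the same holds with $Q_1^{-1}f_4$ in place of $u_1$ on the right. By \eqref{eq:power}, $Q_{i+1}EQ_i=e^{iO(\ell^4)Y^2}$, and $\|Y^2f_i\|\leq C\ell^{-2}$. Thus the cut-off profiles $g_i=\zeta(4\ell Y)\,U(L_i)u_i$ satisfy, for small $\ell$ and all $i$ modulo $4$,
\begin{equation}\label{eq:profiles}
\|g_i-U(L_i)u_i\|+\bigl\|\mp e^{ikL_i}Eg_i-u_{i+1}\bigr\|\leq C\delta_1\,.
\end{equation}

\textbf{Step 2:} We reflect the profiles exactly. Let $(t,y)$ and $(t',y')$ be the coordinates of the legs arriving at and leaving $A_i$. At arclength $s$ from $A_i$ along the facet,
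\[
t-L_i-t'=-\frac{\cos\iota}\rho s^2+O(s^3)\,,\qquad y=s\cos\iota+O(s^2)\,,\qquad y'=s\cos\iota+O(s^2)\,.
\]
Parametrize the facet by $Y'=\sqrt k\,y'$. Then $\sqrt k\,y-Y'$ and $k(t-L_i-t')+pY'^2/2$ are $O(k^{-1/2})$ on bounded sets, together with all their derivatives. We look for $h_{i+1}$ such that
\begin{equation}\label{eq:sum}
e^{ikt}g_i(\sqrt k\,y)+e^{ikt'}h_{i+1}(\sqrt k\,y')
\end{equation}
satisfies the boundary condition on the facet.

In the Dirichlet case this requirement defines $h_{i+1}$. In the Neumann case, with $\nu$ the inner normal,
\[
(ik)^{-1}\partial_\nu\bigl(e^{ikt'}h(\sqrt k\,y')\bigr)=e^{ikt'}\bigl((\partial_\nu t')\,h-ik^{-1/2}(\partial_\nu y')\,h'\bigr)\,,
\]
and $\partial_\nu t'\to\cos\iota$, $\partial_\nu t\to-\cos\iota$. Two terms of the Neumann series in $k^{-1/2}$ give an $h_{i+1}$ for which the normal derivative of \eqref{eq:sum} equals $e^{ikt'}r(Y')$, with $r$ bounded in $C_0^\infty$ as $K\to\infty$. In both cases $h_{i+1}$ and $r$ are supported in $|Y'|<1/(15\ell)$, and
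\[
h_{i+1}=\mp e^{ikL_i}Eg_i+o(1)\qquad\text{in }C^\infty\,.
\]
By \eqref{eq:profiles}, the functions $h_i-u_i$ and $d_i:=g_i-U(L_i)h_i$ have norm at most $C\delta_1$.

\textbf{Step 3:} We connect $h_i$ to $g_i$ along the $i$-th leg. Let $\tau\colon\R\to[0,L_i]$ be smooth, equal to $0$ in a neighborhood of $(-\infty,0]$ and equal to $L_i$ in a neighborhood of $[L_i,\infty)$. Put
\[
v_i(t,\cdot)=U(\tau(t))h_i+\frac{\tau(t)}{L_i}\,U(\tau(t)-L_i)d_i\,.
\]
Then $v_i=h_i$ near the beginning of the leg, $v_i=g_i$ near its end, and
\[
(2i\partial_t+\partial_Y^2)v_i=(1-\tau')\,\partial_Y^2v_i+\frac{2i\tau'}{L_i}\,U(\tau-L_i)d_i\,.
\]
The $v_i(t,\cdot)$ stay in a bounded set of Schwartz functions which depends only on $\ell$. We may therefore choose $\tau$, independently of $K$, with $\|1-\tau'\|_{L^2(0,L_i)}$ so small that both $(2i\partial_t+\partial_Y^2)v_i$ and $v_i-U(t)u_i$ have norm at most $C\delta_1$ in $L^2((0,L_i)\times\R)$.

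Let $\Psi$ be the sum over the four legs of the functions
\[
k^{1/4}e^{ikt}\,v_i(t,\sqrt k\,y)\,\zeta(k^{1/3}y)\,.
\]
Near the ends of its leg each term is supported in $|y|<P/15$. By \eqref{eq:rho} its support therefore meets the boundary only in the two facets of that leg, and there $\Psi$ is $k^{1/4}$ times \eqref{eq:sum}. We have
\[
(\Delta+k^2)\bigl(e^{ikt}v_i(t,\sqrt k\,y)\bigr)=e^{ikt}\bigl(k(2i\partial_t+\partial_Y^2)v_i+\partial_t^2v_i\bigr)\,.
\]
The last cut-off contributes $O(k^{-\infty})$, and within the domain $t$ leaves $[0,L_i]$ only by $O(k^{-1/2})$. This gives \eqref{eq:quasimode}. It also gives \eqref{eq:firstleg}, since the other three terms vanish in the region considered there.

In the Neumann case we finally subtract $k^{1/4}e^{ikt'}r(Y')\,n\,\zeta(kn)$ at each vertex. Here $n$ is the distance to the facet, and $t'$ and $Y'$ are evaluated at the nearest point of the facet. This makes the normal derivative vanish. The correction is $O(k^{-3/4})$, its image under $\Delta+k^2$ is $O(k^{5/4})$, and its support has area $O(k^{-3/2})$. So it changes $(\Delta+k^2)\Psi$ by $O(k^{1/2})$ in norm, which is negligible.
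\end{proof}

\section{Oscillation of the remainder}\label{sec:main}

The main work of this section goes into the following proposition, according to which the remainder jumps at the frequency~\eqref{eq:k}.

\begin{proposition}\label{prop:jump}
There is an absolute constant $\delta\in(0,1/3)$ with the following property. For every sufficiently small $\ell$ there is a compactly supported probability measure $\mathfrak m$ on $\R$ such that
\[
\int\bigl(\Rem_{\Omega_{a,b,\sigma}}(k+s)-\Rem_{\Omega_{a,b,\sigma}}(k-s)\bigr)\,d\mathfrak m(\sigma)\geq\delta\ell^2K
\]
for all large $K$, all $a,b,k$ as in \eqref{eq:k} and all $s\in[2\delta,3\delta]$.
\end{proposition}

The parameters are chosen in the following order: first $\delta$, then $\ell$, then $\mathfrak m$, and last $K$.

\subsection{Some auxiliary operators}

Let $\Omega=\Omega_{a,b}$. For $\sigma\in\mathbb C$ in a bounded set and $K$ large, let $H_\sigma$ be the operator in $L^2(\Omega)$ associated with the form
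\[
\frac1{2k}\int_\Omega\Bigl(|\nabla v|^2-\frac{2\sigma}KF'(x_1)|\partial_1v|^2-k^2|v|^2\Bigr)dx
\]
on $H_0^1(\Omega)$ or $H^1(\Omega)$, according to the boundary condition. This is a holomorphic family of operators with compact resolvent, which are self-adjoint and real for real $\sigma$. Since $F'\geq0$, taking the imaginary part of the form shows that
\begin{equation}\label{eq:resolvent}
\|(H_\sigma-z)^{-1}\|\leq1/\Im z\qquad\text{if }\Im\sigma\geq0\text{ and }\Im z>0\,.
\end{equation}

Let $\sigma$ be real, and let $J=1+\sigma K^{-1}F'$ be the Jacobian of \eqref{eq:stretch}. We pull back a function on $\Omega_{a,b,\sigma}$ and multiply it by $J^{1/2}$. This is a unitary map, and it turns the Dirichlet integral into
\[
\int_\Omega\Bigl(J^{-2}\Bigl|\partial_1v-\frac{J'}{2J}v\Bigr|^2+|\partial_2v|^2\Bigr)dx\,.
\]
This form differs from that of $2kH_\sigma+k^2$ by $O(K^{-2}\|\nabla v\|^2+\|v\|^2)$. By the min-max principle the eigenvalues near $k^2$ differ by $O(1)$. Hence, for $s\in[2\delta,3\delta]$,
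\begin{equation}\label{eq:comparison}
N_{\Omega_{a,b,\sigma}}((k+s)^2)-N_{\Omega_{a,b,\sigma}}((k-s)^2)\geq\Tr\one_{[-s',s']}(H_\sigma)\quad\text{with }s'=s-O(K^{-1})\,.
\end{equation}
We bound the trace on the right from below by testing it with two families of wave packets.

\subsection{Contribution from the bulk}

Let $\mathcal U^+$ be the open set of all $(x,\omega)\in\D\times\Sph^1$ such that $\omega_1\neq0$ and the ray from $x$ in direction $\omega$ leaves $\D$ at a point with $|x_1|>6\ell$. Let $\mathcal U$ be the union of $\mathcal U^+$ and its image under $\omega\mapsto-\omega$. Up to a null set, the complement of $\mathcal U$ consists of chords with both endpoints in two arcs of length $O(\ell)$, so it has measure $O(\ell^2)$. We can therefore choose a compact set $Z^+\subset\mathcal U^+$ such that the union $Z_1$ of $Z^+$ and its image under $\omega\mapsto-\omega$ satisfies
\[
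|Z_1|\geq2\pi^2-C\ell^2\,.
\]

Let $\chi_1\in C_0^\infty(\R^2)$ be real, normalized in $L^2$, and supported in a ball around the origin whose radius is sufficiently small depending on $Z_1$. Put
\[
\phi_{x,\omega,\rho}(x')=\chi_1(x'-x)\,e^{i(k+\rho)\omega\cdot x'}\,.
\]
For $(x,\omega)\in Z_1$ these functions are supported in $\Omega$. With a large parameter $\Sigma$, define
\[
\Pi_1=\frac k{(2\pi)^2}\int_{Z_1}\int_{-\Sigma^3}^{\Sigma^3}|\phi_{x,\omega,\rho}\rangle\langle\phi_{x,\omega,\rho}|\,d\rho\,dx\,d\omega\,.
\]
By Plancherel's theorem in polar coordinates, $0\leq\Pi_1\leq1+o(1)$.

Consider the harmonic measure of the half-disk $\{|\sigma|<\Sigma^5,\ \Im\sigma>0\}$, seen from the point $i\Sigma$. It gives the semicircle the mass $O(\Sigma^{-4})$. Let $\mathfrak m$ be its restriction to the diameter, normalized to have mass one.

\begin{lemma}\label{lem:bulk}
If $\Sigma$ is large depending on $\ell$ and $\delta$, and $K$ is large, then for all $s\in[\delta,3\delta]$,
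\[
\int\Tr\bigl(\Pi_1\one_{[-s,s]}(H_\sigma)\bigr)\,d\mathfrak m(\sigma)\geq k\,(s-C\delta\ell^2)\,.
\]
\end{lemma}

\begin{proof}
Fix $z$ with $\Im z>0$. In this proof the constants in $O(\cdot)$ may depend on $z$, $\ell$, $Z_1$ and $\chi_1$. Those in $O(K^{-1})$ may also depend on $\Sigma$.

Let $(x,\omega)\in Z^+$, $|\rho|\leq\Sigma^3$ and $\phi=\phi_{x,\omega,\rho}$. By \eqref{eq:resolvent}, the function $\sigma\mapsto\langle\phi,(H_\sigma-z)^{-1}\phi\rangle$ is holomorphic and bounded by $1/\Im z$ in the half-disk. Hence
\begin{equation}\label{eq:poisson}
\int\langle\phi,(H_\sigma-z)^{-1}\phi\rangle\,d\mathfrak m(\sigma)=\langle\phi,(H_{i\Sigma}-z)^{-1}\phi\rangle+O(\Sigma^{-4})\,.
\end{equation}

We compute the right side by geometric optics. Let $V=(k/K)\,\omega_1^2F'\geq0$. For $v$ in a bounded subset of $C_0^\infty(\D)$,
\[
(H_{i\Sigma}-z)\bigl(e^{i(k+\rho)\omega\cdot x'}v\bigr)=e^{i(k+\rho)\omega\cdot x'}\bigl(-i\omega\cdot\nabla-i\Sigma V+\rho-z\bigr)v+O(K^{-1})\,.
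\]
The transport equation $(-i\omega\cdot\nabla-i\Sigma V+\rho-z)v=\chi_1(\cdot-x)$ has the solution
\[
v(x')=i\int_0^\infty e^{i(z-\rho)t}\exp\Bigl(-\Sigma\int_0^tV(x'-t'\omega)\,dt'\Bigr)\chi_1(x'-t\omega-x)\,dt\,,
\]
which is supported in a thin tube around the ray from $x$ in direction $\omega$.

Since $Z^+$ is a compact subset of $\mathcal U^+$, this tube passes through a stretch of fixed length on which $V$ is bounded away from zero, after leaving the support of $\chi_1(\cdot-x)$ and before reaching $\partial\D$. Beyond that stretch $v=O(e^{-c_0\Sigma})$, with $c_0>0$ depending only on $\ell$ and $Z^+$. We cut off $v$ there, still inside $\D$, and use \eqref{eq:resolvent}. This gives
\[
\langle\phi,(H_{i\Sigma}-z)^{-1}\phi\rangle=i\int_0^\infty e^{i(z-\rho)t}\,\Gamma(t)\,dt+O(e^{-c_0\Sigma})+O(K^{-1})\,,
\]
where
\[
\Gamma(t)=\int_{\R^2}\chi_1(x'-x)\,\chi_1(x'-t\omega-x)\exp\Bigl(-\Sigma\int_0^tV(x'-t'\omega)\,dt'\Bigr)dx'\,.
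\]
The function $\Gamma$ is supported in a fixed compact set, $\Gamma(0)=1$ and $\|\Gamma\|_{C^2}=O(\Sigma^2)$. Therefore an integration by parts gives
\[
\int_{-\Sigma^3}^{\Sigma^3}\int_0^\infty e^{i(z-\rho)t}\,\Gamma(t)\,dt\,d\rho=\int_0^\infty\frac{2\sin(\Sigma^3t)}t\,e^{izt}\,\Gamma(t)\,dt=\pi+O(\Sigma^{-1})\,.
\]

For real $\sigma$, complex conjugation shows that $\phi_{x,\omega,\rho}$ and $\phi_{x,-\omega,\rho}$ have the same spectral measure with respect to $H_\sigma$. So the left side of \eqref{eq:poisson} does not change under $\omega\mapsto-\omega$, and we may integrate over all of $Z_1$. We find that the positive measure
\[
\mathfrak n(I)=k^{-1}\int\Tr\bigl(\Pi_1\one_I(H_\sigma)\bigr)\,d\mathfrak m(\sigma)
\]
satisfies
\[
\Im\int_\R\frac{d\mathfrak n(t)}{t-z}=\pi\,\frac{|Z_1|}{(2\pi)^2}+O(\Sigma^{-1})+O(K^{-1})\,.
\]
Pointwise convergence of Poisson integrals of positive measures implies vague convergence of the measures. So, as first $K\to\infty$ and then $\Sigma\to\infty$, the measure $\mathfrak n$ converges vaguely to $(2\pi)^{-2}|Z_1|\,dt$, whatever the choice of $a$ and $b$. The limit has no atoms, so $\mathfrak n([-s,s])$ converges uniformly for $s\in[\delta,3\delta]$. Since $(2\pi)^{-2}|Z_1|\geq1/2-C\ell^2$, the lemma follows.
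\end{proof}

\subsection{Contribution from the periodic orbits}

Let $\chi_2\in C_0^\infty(\R)$ be non-negative, even and normalized in $L^2$, with support in a sufficiently small absolute interval. For $(x,\omega)\in\R^2\times\Sph^1$ put
\[
\varphi_{x,\omega}(x')=k^{1/4}e^{ik\omega\cdot x'}\chi_2\bigl(\omega\cdot(x'-x)\bigr)\,\chi_2\bigl(\sqrt k\,\omega^\perp\cdot(x'-x)\bigr)\,.
\]
The operator $k\iint|\varphi_{x,\omega}\rangle\langle\varphi_{x,\omega}|\,dx\,d\omega$ on $L^2(\R^2)$ is the Fourier multiplier with symbol
\[
\vartheta\mapsto\sqrt k\int_{\Sph^1}|\hat\chi_2(\vartheta\cdot\omega-k)|^2\,|\hat\chi_2(\vartheta\cdot\omega^\perp/\sqrt k)|^2\,d\omega\,.
\]
This symbol is bounded by an absolute constant $C_0$. Indeed, where $\vartheta\cdot\omega\geq k/2$ we substitute $u=\vartheta\cdot\omega^\perp/\sqrt k$, for which $\sqrt k\,d\omega\leq2\,du$, and elsewhere the integrand is $O(k^{-\infty})$.

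Let $(\alpha,\beta)\in\mathcal I_a\times\mathcal I_b$, $(\xi,\eta)\in\mathcal S$ and $t_0\in[3/4,5/4]$. In the coordinates of the first leg consider the line
\[
\sqrt k\,y=\xi+\eta_*t\,,\qquad\eta_*=\eta-\xi/L_1\,.
\]
Let $x$ be its point with $t=t_0$, and let $\omega$ be its direction, oriented by increasing $t$. We denote by $Z_2$ the set of all pairs $(x,\omega)$ obtained in this way, and we put
\[
\Pi_2=\frac k{C_0}\int_{Z_2}|\varphi_{x,\omega}\rangle\langle\varphi_{x,\omega}|\,dx\,d\omega\,.
\]
Then $0\leq\Pi_2\leq1$.

\begin{lemma}\label{lem:cluster}
Let $\delta_1=c_1\delta$ with a sufficiently small absolute constant $c_1$. If $\delta$ is small, $\ell$ is small depending on $\delta$, and $K$ is large, then for all $\sigma$ in the support of $\mathfrak m$,
\[
\Tr\bigl(\Pi_2\one_{[-\delta,\delta]}(H_\sigma)\bigr)\geq c\,\delta\log(1/\delta)\,\ell^2k\,.
\]
\end{lemma}

\begin{proof}
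We first bound the measure of $Z_2$. The line above passes within distance $P/50$ of both $A_0$ and $A_1$, so it determines $(\alpha,\beta)$. For fixed $(\alpha,\beta)$ we have $k\,dx\,d\omega=(1+o(1))\,dt_0\,d\xi\,d\eta$. Moreover, for small $\delta_1$ and for $\ell$ small depending on $\delta_1$,
\[
|\mathcal S|\geq\int_{100\delta_1/\ell}^{1/(100\ell)}\Bigl(\frac{\delta_1}{\ell^2\xi}-1\Bigr)d\xi\geq\frac{\delta_1\log(1/\delta_1)}{2\ell^2}\,.
\]
There are at least $\ell^4K$ pairs $(\alpha,\beta)$, and so
\begin{equation}\label{eq:Z2}
k|Z_2|\geq c\,\delta_1\log(1/\delta_1)\,\ell^2K\,.
\end{equation}

Now fix $(x,\omega)\in Z_2$, and let $\Psi$ be the corresponding function from Lemma~\ref{lem:quasimode}. Let $G(Y)=\pi^{-1/4}e^{-(1+i/L_1)Y^2/2}$. Then $u_1(Y)=e^{i\eta_*Y}G(Y-\xi)$ up to a constant phase, and by Galilean invariance
\[
(U(t)u_1)(Y)=e^{i\eta_*Y-i\eta_*^2t/2}\,(U(t)G)(Y-\xi-\eta_*t)
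\]
up to the same phase. On the other hand, $\omega$ makes the angle $\arctan(\eta_*/\sqrt k)$ with the first leg. So, up to a constant phase and an error $o(1)$ in $L^2$,
\[
\varphi_{x,\omega}=k^{1/4}e^{ikt}\,e^{i\eta_*Y-i\eta_*^2t/2}\,\chi_2(t-t_0)\,\chi_2(Y-\xi-\eta_*t)\,.
\]
It follows from \eqref{eq:firstleg} that
\[
|\langle\varphi_{x,\omega},\Psi\rangle|\geq\Bigl|\iint\chi_2(t-t_0)\,\chi_2(Y)\,(U(t)G)(Y)\,dt\,dY\Bigr|-C\delta_1\geq c-C\delta_1\,.
\]
In the last step we used that $|(U(t_0)G)(0)|\geq c$ and that $\chi_2\geq0$ has small support.

Since $F'=0$ on the support of $\Psi$, the function $\Psi$ lies in the domain of $H_\sigma$, and $\|H_\sigma\Psi\|\leq C\delta_1$ by \eqref{eq:quasimode}. Hence the part of $\Psi$ with spectrum outside $[-\delta,\delta]$ has norm at most $C\delta_1/\delta=Cc_1$. For small $c_1$ we conclude that
\[
\|\one_{[-\delta,\delta]}(H_\sigma)\varphi_{x,\omega}\|\geq c\,.
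\]
Squaring, integrating over $Z_2$ and using \eqref{eq:Z2} proves the lemma.
\end{proof}

\subsection{Gathering the contributions}

\begin{proof}[Proof of Proposition~\ref{prop:jump}]
We first show that the two families are almost orthogonal. If $(x,\omega)\in Z_2$ and $x'$ lies in the support of $\varphi_{x,\omega}$, then the chord through $x'$ with direction $\omega$ lies in the strip $|x_1|\leq5\ell$. So $(x',\omega)\notin\mathcal U$, and its distance from $Z_1$ is bounded below independently of $K$. As the support of $\chi_1$ is small, a packet from $Z_1$ and a packet from $Z_2$ either have disjoint supports or have directions at a distance bounded below. In the second case their inner product is $O(k^{-\infty})$, by integration by parts.

Write $\Pi_j=T_jT_j^*$, where $T_j$ maps a square integrable coefficient function to the corresponding superposition of packets. Then $T_1^*T_2$ has Hilbert--Schmidt norm $O(k^{-\infty})$, and hence
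\[
\|\Pi_1+\Pi_2\|\leq\max_j\|\Pi_j\|+\|T_1^*T_2\|\leq1+o(1)\,.
\]
Together with Lemmas~\ref{lem:bulk} and~\ref{lem:cluster} this gives, for $s\in[\delta,3\delta]$,
\[
\int\Tr\one_{[-s,s]}(H_\sigma)\,d\mathfrak m(\sigma)\geq k\bigl(s+(c\log(1/\delta)-C)\,\delta\ell^2-o(1)\bigr)\,.
\]
The constants $c$ and $C$ are absolute, so we can fix $\delta$ with $c\log(1/\delta)-C\geq2$. By \eqref{eq:perimeter}, the two smooth terms in the definition of $\Rem$ change by $ks+o(K)$ between $k-s$ and $k+s$. The proposition now follows from \eqref{eq:comparison}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $\ell$ be small, let $\mathfrak m$ be as in Proposition~\ref{prop:jump}, and put $K=\sqrt{\Lambda/\pi}$. We choose three independent random variables $k_0$, $u$ and $\sigma$ as follows:
\begin{itemize}
\item $k_0/K$ has a fixed smooth density with compact support in $(1,\min\{2,\sqrt q\})$;
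\item $u$ has a fixed smooth even density with support in $[-1/10,1/10]$;
\item $\sigma$ has the law $\mathfrak m$.
\end{itemize}
We put
\[
a=\sqrt{\pi/k_0}\;e^{u}\,,\qquad b=\sqrt{\pi/k_0}\;e^{-u}\,,\qquad\Omega=\Omega_{a,b,\sigma}\,.
\]
Then $a$ and $b$ are admissible and $\pi/(ab)=k_0$.

The triples $(a,k_0,\sigma)$ and $(b,k_0,\sigma)$ have the same law. Hence Lemma~\ref{lem:local} gives
\[
\mathbb E\,\overline\Rem_\Omega(k_0)=\mathbb E\,\overline\Rem_{\Omega_{a,a,\sigma}}(k_0)\,.
\]
The pair $(\sqrt K\,a,\,k_0/K)$ has a smooth, compactly supported density which does not depend on $K$. So we can integrate first over $k_0$, with $a$ and $\sigma$ fixed, and Lemma~\ref{lem:average} shows that the right side is $o(K)$. Using also the first bound in that lemma and the decay of $\psi$, we obtain
\begin{equation}\label{eq:meanzero}
\mathbb E\int_{|t|\leq\sqrt K}\psi(t)\,\Rem_\Omega(k_0+t)\,dt=o(K)\,.
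\end{equation}

Let $m_+$ and $m_-$ be the supremum and the infimum of $\Rem_\Omega(k_0+t)$ over all values of the random variables and all $|t|\leq\sqrt K$. With $k=k_0+\pi/8$ and $s\in[2\delta,3\delta]$, Proposition~\ref{prop:jump} implies
\[
m_+-\mathbb E\,\Rem_\Omega(k-s)\geq\delta\ell^2K
\qquad\text{and}\qquad
\mathbb E\,\Rem_\Omega(k+s)-m_-\geq\delta\ell^2K\,.
\]
By \eqref{eq:meanzero}, and since the integrand below is non-negative and $\psi>0$,
\[
m_++o(K)=\int_{|t|\leq\sqrt K}\psi(t)\bigl(m_+-\mathbb E\,\Rem_\Omega(k_0+t)\bigr)dt\geq c\,\ell^2K\,.
\]
In the same way, $-m_-+o(K)\geq c\,\ell^2K$.

Thus, for either boundary condition, there are a domain $\Omega=\Omega_{a,b,\sigma}$ and a frequency $\kappa=k_0+O(\sqrt K)$ with $\pm\Rem_\Omega(\kappa)\geq c\,\ell^2K$. Let $\lambda=|\Omega|\kappa^2$, which lies in $[\Lambda,q\Lambda]$ for large $\Lambda$, and let $\widetilde\Omega=|\Omega|^{-1/2}\Omega$. By \eqref{eq:disk} and \eqref{eq:perimeter},
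\[
\pm\bigl(N_{\widetilde\Omega}(\lambda)-N_B(\lambda)\bigr)=\pm\Rem_\Omega(\kappa)-\frac{\Haus^1(\partial\Omega)-2\pi}{4\pi}\,\kappa+o(K)\geq\bigl(c\,\ell^2-C\ell^3-o(1)\bigr)K\,.
\]
The constants $c$ and $C$ are absolute and, in particular, independent of $q$. It remains to choose $\ell$ so small that $C\ell\leq c/2$ and that the radial function of $\widetilde\Omega$ is $\eps$-close to $\pi^{-1/2}$ in $C^1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $c$ be the constant in Theorem~\ref{thm:local} for $\eps=1$, and let $q>1$. For large $\lambda$ that theorem provides a $\lambda'\in[\lambda/q^2,\lambda/q]$ and a corresponding domain $\Omega$. We dilate $\Omega$ to have area $\lambda'/\lambda$ and add a distant disk of area $1-\lambda'/\lambda$. The resulting set has unit area, and its counting function at $\lambda$ equals $N_\Omega(\lambda')+N_B(\lambda-\lambda')$. By \eqref{eq:disk},
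\[
\pm\bigl(N_\Omega(\lambda')+N_B(\lambda-\lambda')-N_B(\lambda)\bigr)\geq\Bigl(\frac cq-\sqrt{\frac{1-q^{-2}}{4\pi}}-o(1)\Bigr)\sqrt\lambda\,.
\]
The theorem follows by choosing $q$ close to $1$.
\end{proof}

\section{Domains of almost minimal perimeter}\label{sec:perimeter}

In this section we prove Theorem~\ref{thm:perimeter}. The notation is independent of that in Sections~\ref{sec:geometry} and~\ref{sec:main}.

Let $S$ be the unilateral shift on the space of square summable sequences $(v_n)_{n\geq0}$, and let $P_0=[S^*,S]$ be the projection onto the first coordinate. Given $k>0$ and an absolutely continuous, positively oriented, $2\pi$-periodic parametrization $\gamma$ of a Jordan curve $\partial\Omega\subset\mathbb C$, define unitary operators $W(s)$ by
\[
W'=\mathcal AW\,,\qquad W(0)=1\,,\qquad\mathcal A=-\frac{ik}2\bigl(\gamma'S^*+\overline{\gamma'}S\bigr)\,.
\]
The operator $W(2\pi)$ is the boundary monodromy of Tang and Wang~\cite{TW1}. We use the following result of Baur \cite[Theorem~1.1]{Baur}. The operator $W(2\pi)-1$ is trace class, and if $e^{i\theta_1},e^{i\theta_2},\dots$, with $\theta_i\in(0,2\pi)$, are the eigenvalues of $W(2\pi)^*$ different from $1$, then
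\begin{equation}\label{eq:baur}
\#\{n:\lambda_n^{\mathrm D}(\Omega)\leq k^2\}=\frac{|\Omega|}{4\pi}k^2-\frac1{2\pi}\sum_i\theta_i\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:perimeter}]
We rescale the domains to have area $\pi$ and write $k=k_j\to\infty$ for the frequency. The index $j$ is mostly suppressed, all limits are taken as $j\to\infty$, and we may pass to subsequences. By \eqref{eq:baur} and \eqref{eq:disk} it suffices to show that
\begin{equation}\label{eq:goal}
\sum_i\theta_i\geq\pi k-o(k)\,.
\end{equation}
We do this by showing that the spectral measures of about $k$ wave packets become uniform on the circle.

\textbf{Step 1:} We introduce the wave packets. Parametrize the boundary with constant speed, $\gamma(s)=\sum_nc_ne^{ins}$. As in Hurwitz's proof of the isoperimetric inequality, $\sum n|c_n|^2=1$ and $\sum n^2|c_n|^2\to1$. After a rotation we therefore have $\gamma'=ie^{is}q(s)$, where $q$ is bounded and $\epsilon:=|q-1|\to0$ in $L^2(0,2\pi)$.

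Let $\chi\in C_0^\infty(\R)$ be real and normalized in $L^2$, and put
\[
v^{x,\phi}_n=k^{-1/4}\chi\bigl((n-kx)/\sqrt k\bigr)\,e^{-in\phi}\,.
\]
Then
\begin{equation}\label{eq:resolution}
\frac k{2\pi}\int_\R\int_0^{2\pi}|v^{x,\phi}\rangle\langle v^{x,\phi}|\,d\phi\,dx=1\,.
\end{equation}
Write $v(s)=W(s)v^{x,\phi}$. By \eqref{eq:resolution}, for every integer $N\geq1$ the quantity
\begin{equation}\label{eq:good}
\int_0^{2\pi N}\bigl(1+k\epsilon(s)\bigr)\bigl(|v_0(s)|^2+|v_1(s)|^2\bigr)\,ds
\end{equation}
tends to zero in $L^1(dx\,d\phi)$. Along a subsequence it tends to zero for all $N$ and almost every $(x,\phi)$. Fix such a point with $0<x<1+\sin\phi$, and put $m=x-\sin\phi\in(-1,1)$.

The classical motion starting from this point is given by $x(0)=x$, $r(0)=\cos\phi$ and
\[
x'=-r\,,\qquad r'=x-m\,,
\]
where $r$ changes sign whenever $x$ reaches $0$. It satisfies $r^2+(x-m)^2=1$ and has period $\pi+2\arcsin m$. The zeros of $x$ are transversal. The functions $x^2$ and $xr$ are Lipschitz, and
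\begin{equation}\label{eq:classical}
(x^2)'=-2xr\,,\qquad(xr)'=\Phi(x)\,,\qquad\Phi(x):=(x-m)^2+x(x-m)-1\,.
\end{equation}

\textbf{Step 2:} We show that $v(s)$ follows the classical motion. Let $X$ be multiplication by $n/k$, and write $e^{-is}S=R+iT$ with self-adjoint $R$ and $T$. Then $R^2+T^2=1-P_0/2$ and $XP_0=0$, and the commutators of $X$ with $R$ and $T$ are $O(1/k)$.

For a family of operators $A(s)$ let $\mathcal DA=\partial_sA+[A,\mathcal A]$. Then $(Av)'=\mathcal A(Av)+(\mathcal DA)v$, so $\|Av\|$ changes at most at the rate $\|(\mathcal DA)v\|$. A computation gives
\[
\mathcal DX=-R+O(\epsilon)\,,\qquad\mathcal DR=T-\tfrac k2(\Re q)P_0\,,\qquad\mathcal DT=-R-\tfrac k2(\Im q)P_0\,,
\]
where $O(\epsilon)$ is a linear combination of $S$ and $S^*$. In particular, $\|X^iv(s)\|$ stays bounded for every $i$ on bounded intervals of $s$.

Let $M=X-T-m$. Then $\|Mv(0)\|\to0$, and
\[
\frac d{ds}\|Mv\|^2=2\Re\langle Mv,(\mathcal DM)v\rangle\leq C\epsilon\,\|Mv\|+Ck\epsilon\bigl(|v_0|^2+|v_1|^2\bigr)\,.
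\]
Since \eqref{eq:good} tends to zero, $\|Mv(s)\|\to0$ locally uniformly in $s$. By the Cauchy--Schwarz inequality and the moment bounds, also $\|XMv(s)\|\to0$.

Because $XP_0=0$, the singular term in $\mathcal DR$ drops out of $\mathcal D(XR)$, and
\[
\mathcal D(XR)=T^2+XT-1+\tfrac12P_0+O(\epsilon)\,.
\]
We may replace $T$ by $X-m$ when this operator acts on $v$. Thus, with errors tending to zero in $L^1_{\mathrm{loc}}(ds)$,
\begin{equation}\label{eq:quantum}
\mathcal D(X^2)v=-2XRv+o(1)\,,\qquad\mathcal D(XR)v=\Phi(X)v+o(1)\,.
\end{equation}

Let $e_0(s)$, $e_1(s)$ and $e_2(s)$ be the upper limits as $j\to\infty$ of the norms of
\[
\bigl(X-x(s)\bigr)v(s)\,,\qquad\bigl(X^2-x(s)^2\bigr)v(s)\,,\qquad\bigl(XR-x(s)r(s)\bigr)v(s)\,,
\]
respectively. These functions are locally bounded and vanish at $s=0$. Since $X\geq0$, we have $x(s)e_0(s)\leq e_1(s)$. By \eqref{eq:classical} and \eqref{eq:quantum}, if $e_1$ and $e_2$ vanish at $s_0$, then for $s>s_0$
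\[
e_1(s)\leq2\int_{s_0}^se_2\,,\qquad e_2(s)\leq C\int_{s_0}^s(e_0+e_1)\,.
\]
Let $s_1>s_0$ be the next zero of $x$. On compact subintervals of $[s_0,s_1)$ the function $x(s)$ is bounded below by a positive multiple of $s-s_0$. There $e_0(s)$ is therefore bounded by a multiple of $\sup_{[s_0,s]}e_2$, and Gr\"onwall's lemma gives $e_1=e_2=0$ on $[s_0,s_1)$. By the two integral inequalities they also vanish at $s_1$. By induction they vanish for all $s\geq0$.

\textbf{Step 3:} We conclude. For almost every $(x,\phi)$ the period $\pi+2\arcsin m$ is not a rational multiple of $2\pi$. Then, for every $N\geq1$, the pair $(x^2,xr)$ takes different values at $s=0$ and $s=2\pi N$. The operators $X^2$ and $XR$ are the same at these two times, and they are symmetric up to $O(1/k)$. By Step~2, the vectors $v(0)$ and $v(2\pi N)=W(2\pi)^Nv(0)$ are approximate eigenvectors of one of them with different eigenvalues. Hence $\langle v(0),W(2\pi)^Nv(0)\rangle\to0$. Since $\|v(0)\|\to1$, it follows that
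\[
\langle v^{x,\phi},g(W(2\pi)^*)v^{x,\phi}\rangle\to\frac1{2\pi}\int_0^{2\pi}g(e^{i\theta})\,d\theta
\]
for every continuous function $g$ on the unit circle.

Let $0\leq g(e^{i\theta})\leq\theta$ for $0\leq\theta<2\pi$. The region $0<x<1+\sin\phi$ has area $2\pi$. So \eqref{eq:resolution} and Fatou's lemma give
\[
\liminf_{j\to\infty}\frac1k\sum_i\theta_i\geq\liminf_{j\to\infty}\frac1k\Tr g(W(2\pi)^*)\geq\frac1{2\pi}\int_0^{2\pi}g(e^{i\theta})\,d\theta\,.
\]
The supremum of the right side over all such $g$ is $\pi$. This proves \eqref{eq:goal} and thereby the theorem.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:average}}\label{app}

Let $\Omega\in\mathcal C_K$, and let $H$ be the Dirichlet or Neumann Laplacian in $K\Omega$. The boundary of $K\Omega$ has length $O(K)$ and curvature $O(K^{-1/4})$. Boundary normal coordinates are defined in a collar of width $cK^{1/4}$, and in these coordinates the metric is Euclidean up to a factor $1+o(1)$ within distance $K^{1/8}$ of the boundary.

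Consider the closed surface obtained by doubling $K\Omega$ along its boundary. Its metric is Euclidean up to a factor $1+o(1)$ on balls whose radius tends to infinity. For bounded times its heat kernel therefore satisfies uniform Gaussian upper bounds and uniform H\"older estimates \cite{Aronson,SaloffCoste}. In the above coordinates, every limit point of these kernels as $K\to\infty$ is a fundamental solution of the Euclidean heat equation with Gaussian bounds, and so it is the Euclidean heat kernel. The heat kernel of $H$ is obtained by odd or even reflection. Writing $n=\dist(x,\partial(K\Omega))$, we conclude that
\begin{equation}\label{eq:heat}
e^{-tH}(x,x)\leq C/t\quad\text{for }t\leq1\,,
\qquad
e^{-tH}(x,x)\to\frac{1\mp e^{-n^2/t}}{4\pi t}\,.
\end{equation}
The convergence holds for each $t>0$, uniformly for bounded $n$ and in $\Omega$. The first bound gives $N_\Omega(\kappa^2)\leq C(K^2+\kappa^2)$, and hence the first claim of the lemma.

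Let $w$ be as in the lemma, and define $G$ by $G(\kappa^2)=\int_\kappa^\infty w$ for $\kappa\geq0$. Then
\[
\Tr G(H)=\int w(\kappa)\,N_\Omega(K^2\kappa^2)\,d\kappa\,.
\]
Let $\check G(|x-y|)$ be the kernel of $G(-\Delta)$ in $\R^2$. By \eqref{eq:heat} and the continuity theorem for Laplace transforms,
\begin{equation}\label{eq:boundarylayer}
G(H)(x,x)-\check G(0)\to\mp\check G(2n)\,,
\end{equation}
uniformly for bounded $n$. The convergence is also uniform in $w$, because the functions $G$ form a relatively compact set in the uniform norm.

Away from the boundary we use \cite[Theorem~2.1]{FL25} with $d=2$ and $\gamma=1$. It states that, for any open set, either boundary condition and $n\sqrt\lambda\geq1$,
\[
\Bigl|(H-\lambda)_-(x,x)-\frac{\lambda^2}{8\pi}\Bigr|\leq C\lambda\,n^{-2}\,.
\]
Since $G(H)=\int_1^4G''(\lambda)(H-\lambda)_-\,d\lambda$, the left side of \eqref{eq:boundarylayer} is $O(n^{-2})$ for $n\geq1$. The set of points within distance $t$ of the boundary has area at most $CKt$. Hence the region $n\geq n_0$ contributes $O(K/n_0)$ to the integral of the left side of \eqref{eq:boundarylayer}. We integrate over the region $n<n_0$ in normal coordinates, let $K\to\infty$, and then let $n_0\to\infty$. Since
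\[
\check G(0)=\frac1{4\pi}\int w(\kappa)\,\kappa^2\,d\kappa\,,
\qquad
\int_0^\infty\check G(2n)\,dn=\frac1{4\pi}\int w(\kappa)\,\kappa\,d\kappa\,,
\]
the result is
\[
\int w(\kappa)\,\Rem_\Omega(K\kappa)\,d\kappa=o(K)\,.
\]

Finally, passing from $\Rem_\Omega$ to $\overline\Rem_\Omega$ amounts to replacing $w(\kappa)$ by $\int\psi(t)\,w(\kappa-t/K)\,dt$. As $\psi$ is an even Schwartz function of integral one, the two weights differ by $O(K^{-2}(1+|\kappa|)^{-4})$. By the first claim of the lemma this changes the integral by $O(1)$, which completes the proof.
\qed

\end{document}
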